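# A Gidas–Ni–Nirenberg theorem for the complex Monge–Ampère operator, and uniqueness of Kähler–Einstein fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Steiner symmetrization for plurisubharmonic functions. It does not increase the Monge–Ampère energy, and it does not decrease the volume of any sublevel set. We use it to prove the Gidas–Ni–Nirenberg theorem for $(dd^cu)^n=f(z,u)\,dV$, for weak solutions, with no monotonicity, convexity or size condition on the dependence of $f$ on $u$. We then settle the uniqueness problem of Guedj, Kolev and Yeganefar. On every circled strongly pseudoconvex domain, the positively curved Kähler–Einstein filling of mass $M$ is unique, and it exists exactly when $M<(n+1)^n$. On general strongly pseudoconvex domains of dimension $n\ge2$, uniqueness can fail for every $M$ in this range. We also prove the exact isocapacitary inequality for the Bedford–Taylor capacity of the ball.

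## 1. Introduction

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $dV$ for Lebesgue measure, $|E|$ for volume, $B$ for the unit ball and $\mathbb D$ for the unit disc. Throughout, $\Omega\subset\mathbb C^n$ is a bounded strongly pseudoconvex domain with smooth boundary. A *solution* of a Monge–Ampère equation on $\Omega$ is a plurisubharmonic (psh) function $u\in C(\bar\Omega)$ that vanishes on $\partial\Omega$ and satisfies the equation in the Bedford–Taylor sense.

Guedj, Kolev and Yeganefar [GKY] studied the equation
$$
(dd^cu)^n=M\,\frac{e^{-u}\,dV}{\int_\Omega e^{-u}\,dV},\qquad M>0. \tag{KE$_M$}
$$
Its smooth solutions are potentials of positively curved Kähler–Einstein metrics that are conformal to the Levi form on the boundary. Their equation $(MA)_t$ is the case $M=(t/2)^n$. They proved existence for $t=1$, obtained a partial uniqueness theorem, and asked for the range of solvability.

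### Previous results

*Existence.* Solutions exist for $M<(n+1)^n$ on every $\Omega$ (Berman–Berndtsson [BB2]). On the ball there are no smooth solutions for $M\ge(n+1)^n$ (Li [Li]).

*Uniqueness.* Call $\Omega$ *circled* if it contains $0$ and is invariant under $z\mapsto e^{i\theta}z$. For such domains, [GKY] prove uniqueness among circle-invariant solutions, provided $\Omega$ is strictly convex for the metric of one of them. Lu and Phung [LP] prove uniqueness on any $\Omega$ for $M$ below a threshold depending on $\Omega$.

*Symmetry.* Real reflections do not preserve the complex Monge–Ampère operator when $n\ge2$, so the moving plane method of [GNN] is unavailable. Berman and Berndtsson conjectured that solutions of (KE$_M$) on the ball are radial. This was recently proved by Chen and Ma [CM] and by Deng, Wang, Wang and Zhou [DWWZ]. Both proofs use Bochner and Pohozaev identities for the nonlinearity $e^{-u}$, together with the geometry of the round sphere.

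*Inequalities.* For functions on the ball that are already circle-invariant, Schwarz symmetrization does not increase the energy [BB1]. Without invariance it need not preserve plurisubharmonicity. The papers [CM] and [DWWZ] obtain sharp Moser–Trudinger inequalities without invariance. Improving on [ACKPZ], the latter also proves inequality (1.2) below with an extra factor $\exp(1+\frac12+\dots+\frac1n)$.

### New results

Fix $1\le k\le n$ and positive integers $a_1,\dots,a_k$. For $z=(x,w)\in\mathbb C^k\times\mathbb C^{n-k}$ and $\lambda\in\mathbb C$, put
$$
\lambda\cdot x=(\lambda^{a_1}x_1,\dots,\lambda^{a_k}x_k),\qquad \lambda\cdot z=(\lambda\cdot x,w).
$$
*Invariant* means invariant under all $\lambda$ with $|\lambda|=1$. A set is *balanced* if every $\lambda$ with $|\lambda|\le1$ maps it into itself. Write $\Omega_w=\{x:(x,w)\in\Omega\}$.

**Theorem A.** *Suppose that $\Omega$ is invariant and contains a point of the form $(0,w)$. Let $f$ be continuous on $\bar\Omega\times(-\infty,0]$ and positive on $\bar\Omega\times(-\infty,0)$. Assume:*

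(H) *for all $w$, $t<0$ and $c>0$, the set $\{x\in\Omega_w: f(x,w,t)>c\}$ is empty, or is balanced and pseudoconvex.*

*Then every solution of $(dd^cu)^n=f(z,u)\,dV$ is invariant.*

*In particular, if $\Omega=B$ and $f=f(|z|,t)$ is nonincreasing in $|z|$, then every solution is radial.*

Hypothesis (H) holds whenever $f$ is independent of $x$, so it holds for **every** $f=f(u)$. It also holds if $f$ is a nonincreasing function of $|x|$ for fixed $(w,t)$, which is the counterpart of the hypothesis in [GNN].

**Theorem B.** *Let $\Omega$ be circled. More generally, let $\Omega$ contain $0$ and be invariant under an action as above with $k=n$. Then (KE$_M$) has exactly one solution if $M<(n+1)^n$, and no solution if $M\ge(n+1)^n$.*

Thus both extra hypotheses in the uniqueness theorem of [GKY] can be removed. On every circled domain, their equation $(MA)_t$ with $t>0$ is solvable exactly for $t<2(n+1)$.

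Some hypothesis on the domain is necessary, even for arbitrarily small mass.

**Theorem C.** *For every $n\ge2$ and every $0<M<(n+1)^n$, there is a smooth bounded strongly pseudoconvex domain in $\mathbb C^n$ on which (KE$_M$) has a continuum of solutions, all smooth up to the boundary.*

For the last result, let $\rho$ be a defining function of $\Omega$ that is strictly psh near $\bar\Omega$, and set
$$
\mathcal P(\Omega)=\{u\in PSH(\Omega)\cap C(\bar\Omega): A\rho\le u\le0\text{ for some }A>0\},\qquad I(u)=\int_\Omega(-u)(dd^cu)^n .
$$
Let $\operatorname{Cap}(K,\Omega)=\sup\{\int_K(dd^cv)^n: v\in PSH(\Omega),\ -1\le v\le0\}$ be the Bedford–Taylor capacity.

**Theorem D.** *For every $u\in\mathcal P(B)$ there is a radial $v\in\mathcal P(B)$ with*
$$
I(v)\le I(u),\qquad |\{v<t\}|\ge|\{u<t\}|\quad\text{for all }t. \tag{1.1}
$$
*Moreover, every compact $K\subset B$ satisfies*
$$
|K|\le|B|\exp\!\big(-n\operatorname{Cap}(K,B)^{-1/n}\big), \tag{1.2}
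$$
*with equality for balls centred at $0$.*

By (1.1), any bound for $\int_B G(-u)\,dV$ by a nondecreasing function of $I(u)$, with $G$ nondecreasing, reduces to the radial case with no loss in the constant.

### Method

We solve the homogeneous Monge–Ampère equation on $\Omega\times\mathbb D$, with the rotations of $u$ as boundary data. Moving from $\zeta=1$ to $\zeta=0$ deforms $u$ into an invariant function without increasing the energy. The main step, Lemma 3, shows that sublevel sets do not lose volume, and that any gain is already visible to first order at $\zeta=1$. A solution of the equation cannot gain volume to first order, and this forces it to be invariant.

The overall scheme follows Brock's continuous Steiner symmetrization [Br]. Rotated boundary data over a disc appear, for $\mathbb P^1$, in work of Ross and Witt Nyström [RW]. Lemma 3 uses the convexity method of Berndtsson and Lempert [BL], applied to a new functional: the average over the non-invariant sublevel set. The use of geodesics between invariant functions in Section 5 comes from [GKY, BB1, BB2].

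## 2. Preliminaries

We use basic Bedford–Taylor theory [BT1, BT2] freely. By the comparison principle, functions in $\mathcal P(\Omega)$ have finite Monge–Ampère mass, and every solution of an equation with bounded density lies in $\mathcal P(\Omega)$. We also use the following results.

**(T1) Energy inequality** [CP, Ce]. For $u,v\in\mathcal P(\Omega)$ we have $\int(-v)(dd^cu)^n\le I(v)^{1/(n+1)}I(u)^{n/(n+1)}$. By Young's inequality,
$$
\int_\Omega(u-v)(dd^cu)^n\le\frac{I(v)-I(u)}{n+1}. \tag{2.1}
$$

**(T2) Sharp Ohsawa–Takegoshi theorem** [Bł2, GZ]. Let $\Delta$ be a disc with centre $\tau_0$, and let $\mathcal E\subset\mathbb C^k\times\Delta$ be open and pseudoconvex. Every $L^2$ holomorphic function $h$ on the fibre $\mathcal E_{\tau_0}$ has a holomorphic extension $H$ to $\mathcal E$ with $\int_{\mathcal E}|H|^2\le|\Delta|\int_{\mathcal E_{\tau_0}}|h|^2$. (If $\mathcal E$ is disconnected, apply the theorem to each component.)

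**(T3) Berndtsson's theorem** [Be]. Let $\mathcal D\subset\mathbb C^n_z\times\mathbb C^m_\eta$ be a pseudoconvex domain, and let $K_\eta$ be the Bergman kernel of its fibre over $\eta$. Then $\log K_\eta(z,z)$ is psh on $\mathcal D$ or identically $-\infty$.

**(T4) Prékopa's theorem and Dubuc's equality case** [Pr, Du]. If $p(\tau,t)$ is log-concave, so is $\int p(\tau,t)\,dt$. Suppose that $p_0,p_{1/2},p_1\ge0$ have finite positive integrals on $\mathbb R$, that $p_{1/2}(\frac{s+t}2)^2\ge p_0(s)p_1(t)$ for all $s,t$, and that $(\int p_{1/2})^2=\int p_0\int p_1$. Then $p_0$ and $p_1$ agree a.e. with positive multiples of translates of $p_{1/2}$.

**(T5) Existence** [BB2, Theorem 7.2 and Remark 7.3], the smoothness coming from the iteration of [GKY]. For $M<(n+1)^n$, the functional
$$
\mathcal F_M(u)=\log\Big(\frac1{|\Omega|}\int_\Omega e^{-u}dV\Big)-\frac{I(u)}{(n+1)M}
$$
attains its maximum over $\mathcal P(\Omega)$ at a solution of (KE$_M$) that is smooth up to the boundary.

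### Invariant domains

Let $\Omega$ be as in Theorem A. By averaging, we take $\rho$ invariant. Then $\Omega$ is balanced. Indeed, the set of $z\in\Omega$ with $\bar{\mathbb D}\cdot z\subset\Omega$ is open and nonempty. It is closed in $\Omega$, because on it the maximum principle gives $\rho(\lambda\cdot z)\le\rho(z)$ for $|\lambda|\le1$. So every nonempty slice $\Omega_w$ is balanced and pseudoconvex.

Put $\nu=2\sum a_j$, so that $|r\cdot E|=r^\nu|E|$ for $r>0$. Let $D\subset\mathbb C^k$ be nonempty, bounded, open and balanced, and let $h\in L^2(D)$ be holomorphic. Averaging over orbits gives $\int_Dh=|D|\,h(0)$. Hence
$$
|h(0)|^2\le\frac1{|D|}\int_D|h|^2,\qquad K_D(0,0)=\frac1{|D|}. \tag{2.2}
$$

### Envelopes

The next lemma is essentially standard; compare [GKY, §5] and [BB2].

**Lemma 1.** *Let $S$ be $\mathbb D$ or the annulus $\{1<|\zeta|<e\}$. Let $u_\zeta\in\mathcal P(\Omega)$, $\zeta\in\partial S$, be continuous in $\zeta$ for the sup norm, with $u_\zeta\ge A\rho$ for a fixed $A$. Call a psh function $V\le0$ on $\Omega\times S$ a competitor if its upper limit at each $(z,\zeta)\in\Omega\times\partial S$ is at most $u_\zeta(z)$. Let $W$ be the supremum of all competitors, and write $W_\zeta=W(\cdot,\zeta)$.*

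*Then $W$ is psh and extends continuously to $\bar\Omega\times\bar S$. It satisfies $A\rho\le W_\zeta\le0$, and $W_\zeta=u_\zeta$ for $\zeta\in\partial S$. If $b\in C(\bar S)$ is harmonic in $S$ and $I(u_\zeta)\le b(\zeta)$ on $\partial S$, then $I(W_\zeta)\le b(\zeta)$ on $S$.*

*Proof.* Every competitor lies below the harmonic extension in $\zeta$ of $u_\zeta(z)$, which is continuous on $\bar\Omega\times\bar S$. Hence the upper regularization of $W$ is a competitor, and $W$ is psh.

The function $A\rho$ is a competitor. So is $u_{\zeta_0}-\varepsilon+C_\varepsilon\beta(\zeta)$, for $\zeta_0\in\partial S$ and large $C_\varepsilon$. Here $\beta=\operatorname{Re}(\zeta/\zeta_0)-1$ if $\zeta_0$ is on the outer circle, and $\beta=\operatorname{Re}(\zeta_0/\zeta)-1$ if it is on the inner circle. Thus $W$ has the required boundary limits. It is continuous by Walsh's theorem [Wa], and $(dd^cW)^{n+1}=0$ by [BT1].

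For $\varepsilon>0$, put
$$
\phi=\max(W,-\varepsilon)-W,\qquad I_\varepsilon(\zeta)=\int_\Omega\phi(\cdot,\zeta)\,(dd^cW_\zeta)^n .
$$
The function $\phi$ vanishes for $z$ outside a fixed compact subset of $\Omega$. So $I_\varepsilon$ is continuous on $\bar S$, by weak continuity of Monge–Ampère measures under uniform limits. For $0\le\chi\in C_c^\infty(S)$,
$$
\int_SI_\varepsilon\,dd^c\chi=\int_{\Omega\times S}\phi\,(dd^cW)^n\wedge dd^c\chi=\int_{\Omega\times S}\chi\,dd^c\max(W,-\varepsilon)\wedge(dd^cW)^n\ge0 .
$$
The first equality is Fubini's theorem, justified by regularizing $W$. The second is integration by parts together with $(dd^cW)^{n+1}=0$. Thus $I_\varepsilon$ is subharmonic, and so $I_\varepsilon\le b$. Finally, $I_\varepsilon(\zeta)\uparrow I(W_\zeta)$ as $\varepsilon\downarrow0$. ∎

## 3. The symmetrization

Let $\Omega$ be as in Theorem A, and let $u\in\mathcal P(\Omega)$ with $u\ge A\rho$. Apply Lemma 1 with
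$$
S=\mathbb D,\qquad u_\zeta(z)=u(\zeta^{-1}\cdot z).
$$
Then $W_1=u$. We call $u^\#:=W_0$ the *symmetrization* of $u$. Let $\bar u(z)=\frac1{2\pi}\int_0^{2\pi}u(e^{i\theta}\cdot z)\,d\theta$ be the average of $u$ over orbits.

**Lemma 2.**

1. *$W(\lambda\cdot z,\lambda\zeta)\le W(z,\zeta)$ for $z\in\Omega$ and $|\lambda|,|\zeta|\le1$, with equality if $|\lambda|=1$.*
2. *$u^\#$ is invariant, and $u^\#\le\bar u$.*
3. *$I(W_\zeta)\le I(u)$ for all $\zeta$.*
4. *$\|W_r-u\|_{L^1(\Omega)}=O(1-r)$ as $r\uparrow1$.*

*Proof.* For $|\lambda|=1$, the map $(z,\zeta)\mapsto(\lambda\cdot z,\lambda\zeta)$ preserves the boundary data, so it preserves $W$. The maximum principle in $\lambda$ then gives (1). Part (2) follows from (1) and the sub-mean value inequality at $\zeta=0$. Part (3) follows from Lemma 1, since $I(u_\zeta)=I(u)$.

For (4), choose $C>0$ such that $A\rho(r\cdot y)\ge-C(1-r)\ge C\log r$ for $y\in\partial\Omega$ and $0<r\le1$. This is possible because $\rho$ is Lipschitz. On the open set
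$$
O=\{(z,\zeta)\in\Omega\times\mathbb D:\zeta\ne0,\ \zeta^{-1}\cdot z\in\Omega\}
$$
define
$$
V=\max\{A\rho(z),\ u(\zeta^{-1}\cdot z)+C\log|\zeta|\},
$$
and put $V=A\rho$ on the rest of $\Omega\times\mathbb D$.

At a point of $\partial O\cap(\Omega\times\mathbb D)$, the second entry tends to $-\infty$ if $\zeta=0$. Otherwise it tends to $C\log|\zeta|$, which is at most $A\rho(z)$ by the choice of $C$. Hence $V$ is psh, and it is a competitor. Together with (1), this gives
$$
u(z)+C\log r\le W_r(r\cdot z)\le u(z),\qquad z\in\Omega. \tag{3.1}
$$

Extended by $A\rho$ outside $\Omega$, the function $u$ is psh near $\bar\Omega$. So $\nabla u\in L^1(\Omega)$, and therefore $\int_\Omega|u(z)-u(r\cdot z)|\,dV=O(1-r)$. With (3.1) this yields $\int_{r\cdot\Omega}|W_r-u|\,dV=O(1-r)$. The remaining set $\Omega\setminus r\cdot\Omega$ has volume $O(1-r)$, and $W$ is bounded. ∎

The next lemma is the main step. The sets $D_r$ in it are not assumed to be invariant, to be connected, or to contain $0$.

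**Lemma 3.** *Let $G\subset\mathbb C^k$ be bounded, open, balanced and pseudoconvex. Let $U$ be continuous on $G\times\bar{\mathbb D}$ and psh on $G\times\mathbb D$, with $U(\lambda\cdot x,\lambda\zeta)\le U(x,\zeta)$ for $|\lambda|\le1$. Put*
$$
D_r=\{x\in G:U(x,r)<0\},\qquad m(r)=|D_r|,\qquad 0\le r\le1 .
$$

(a) *$m(r)\ge m(1)$ for $0<r\le1$.*

(b) *If $m(0)>m(1)>0$, then $\displaystyle\liminf_{r\uparrow1}\frac{m(r)-m(1)}{1-r}>0$.*

*Proof.* We may assume $D_1\neq\emptyset$. The hypothesis on $U$ then shows that $D_0$ is balanced and contains $0$. It also shows that the sets
$$
E_s=e^s\cdot D_{e^{-s}},\qquad s\ge0,
$$
increase with $s$. The open set
$$
\mathcal E=\{(y,\tau):\operatorname{Re}\tau>0,\ e^{-\tau}\cdot y\in G,\ U(e^{-\tau}\cdot y,e^{-\tau})<0\}
$$
is biholomorphic to a sublevel set of a psh function on $G\times\{\operatorname{Re}\tau>0\}$, so it is pseudoconvex. Its fibre over $\tau$ is $E_{\operatorname{Re}\tau}$, because the hypothesis on $U$ is an equality when $|\lambda|=1$.

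Define
$$
\xi(h)=\frac1{|E_0|}\int_{E_0}h,\qquad \mu(s)=\inf\Big\{\int_{E_s}|h|^2:\ h\in\mathcal O(E_s)\cap L^2,\ \xi(h)=1\Big\}.
$$
The function $\mu$ is nondecreasing. The Cauchy–Schwarz inequality and the choice $h=1$ give
$$
m(1)=\mu(0)\le\mu(s)\le|E_s|=e^{\nu s}m(e^{-s}). \tag{3.2}
$$

*Step 1: $\log\mu$ is concave on $[0,\infty)$.* We use the argument of Guan and Zhou [GZ]. Let $s_0>0$, and let $\Delta\Subset\{\operatorname{Re}\tau>0\}$ be a disc centred at $s_0$. Take $h$ admissible for $\mu(s_0)$, and extend it by (T2) to a function $H$ on the part of $\mathcal E$ over $\Delta$.

Since $H\in L^2(E_0\times\Delta)$, the function $q(\tau)=\xi(H(\cdot,\tau))$ is holomorphic, and $q(s_0)=1$. By the definition of $\mu$,
$$
\int_{E_{s_0}}|h|^2\ge\frac1{|\Delta|}\int_\Delta\int_{E_{\operatorname{Re}\tau}}|H|^2\ge\frac1{|\Delta|}\int_\Delta\mu(\operatorname{Re}\tau)\,|q(\tau)|^2 .
$$
Take logarithms, and use Jensen's inequality and the subharmonicity of $\log|q|^2$. Taking the infimum over $h$ gives
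$$
\log\mu(s_0)\ge\frac1{|\Delta|}\int_\Delta\log\mu(\operatorname{Re}\tau).
$$

The mollifications of $\log\mu$ satisfy the same inequality, so they are concave. Thus $\log\mu$ agrees a.e. on $(0,\infty)$ with a concave function. Being monotone, it agrees with that function everywhere on $(0,\infty)$. Since $\mu(0)\le\mu(0+)$, concavity holds on $[0,\infty)$.

*Step 2: $\liminf_{s\to\infty}e^{-\nu s}\mu(s)\ge m(0)$.* Let $D'\Subset D_0$ be a balanced open neighbourhood of $0$. Such sets exhaust $D_0$: take $D'=\bar{\mathbb D}\cdot N$, with $N$ open and $0\in N\Subset D_0$. For large $s$ we have $D'\subset D_{e^{-s}}$.

Let $h$ be admissible for $\mu(s)$, and put $g(x)=h(e^s\cdot x)$. The average of $g$ over $e^{-s}\cdot E_0$ is $1$, and this set lies within distance $O(e^{-s})$ of $0$. By the Cauchy estimates and (2.2),
$$
1\le|g(0)|+Ce^{-s}\|g\|_{L^2(D')}\le\big(|D'|^{-1/2}+Ce^{-s}\big)\|g\|_{L^2(D')},
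$$
with $C$ independent of $s$ and $h$. Also $\|g\|^2_{L^2(D')}\le e^{-\nu s}\int_{E_s}|h|^2$. Hence $\liminf e^{-\nu s}\mu(s)\ge|D'|$, which proves the claim.

*Step 3.* The function $\ell(s)=\log\mu(s)-\nu s$ is concave on $[0,\infty)$ and bounded below at infinity. It is therefore nondecreasing. By (3.2),
$$
\log m(e^{-s})\ge\ell(s)\ge\ell(0)=\log m(1),
$$
which is (a).

If $m(0)>m(1)$, Step 2 gives $s_1$ with $\ell(s_1)>\ell(0)$. By concavity, $\ell(s)\ge\ell(0)+cs$ on $[0,s_1]$ for some $c>0$. This gives (b). ∎

Apply (a) on each slice $\Omega_w$ to $U=W(\cdot,w,\cdot)-t$, and integrate in $w$. This gives $|\{W_r<t\}|\ge|\{u<t\}|$ for $r>0$ and all $t$. For $\varepsilon>0$ and small $r$, we have $\{W_r<t-\varepsilon\}\subset\{u^\#<t\}$. Letting $\varepsilon\downarrow0$, we obtain
$$
I(u^\#)\le I(u),\qquad|\{u^\#<t\}|\ge|\{u<t\}|\quad\text{for all }t. \tag{3.3}
$$

The equality case rests on an elementary fact.

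**Lemma 4.** *Let $u\le0$ be bounded and continuous on a bounded invariant open set. Let $v\le\bar u$ be bounded and measurable, with $|\{v<t\}|\le|\{u<t\}|$ for a.e. $t<0$. Then $u$ is invariant.*

*Proof.* We have $\int|v|\ge\int|\bar u|=\int|u|\ge\int|v|$. So $v=\bar u$ a.e., and the distribution functions of $v$ and $u$ agree a.e. Hence $\int(u-\bar u)^2=\int u^2-\int\bar u^2=0$. ∎

## 4. Proof of Theorem A

Let $u$ be a solution. Then $u\in\mathcal P(\Omega)$, and we take $W$ as in Section 3. For $v\in\mathcal P(\Omega)$, put
$$
\Phi(v)=\int_\Omega\int_{v(z)}^0f(z,t)\,dt\,dV(z).
$$

*Upper bound.* As $r\uparrow1$, $W_r\to u$ uniformly. Since $f$ is uniformly continuous on compact sets, Lemma 2(4) gives
$$
\Phi(W_r)-\Phi(u)=\int_\Omega(u-W_r)f(z,u)\,dV+o(1-r).
$$
By the equation, the integral equals $\int(u-W_r)(dd^cu)^n$. This is at most $0$, by (2.1) and Lemma 2(3). Hence
$$
\Phi(W_r)-\Phi(u)\le o(1-r). \tag{4.1}
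$$

*Lower bound.* Put
$$
m_{w,t,c}(r)=\big|\{x\in\Omega_w:f(x,w,t)>c,\ W_r(x,w)<t\}\big| .
$$
By Fubini's theorem,
$$
\Phi(W_r)-\Phi(u)=\int dV(w)\int_{-\infty}^0dt\int_0^\infty\big[m_{w,t,c}(r)-m_{w,t,c}(1)\big]\,dc .
$$
(If $k=n$, there is no $w$-integral.) By (H) and Lemma 2(1), Lemma 3 applies with $G=\{x\in\Omega_w:f(x,w,t)>c\}$ and $U=W(\cdot,w,\cdot)-t$. So every bracket is nonnegative.

Let $f_*(t)=\min_{\bar\Omega}f(\cdot,t)$, which is positive for $t<0$. For $c<f_*(t)$ we have $G=\Omega_w$, and we write $m_{w,t}$ for $m_{w,t,c}$. Keeping only these values of $c$, we get from (4.1)
$$
\int dV(w)\int_{-\infty}^0f_*(t)\,\frac{m_{w,t}(r)-m_{w,t}(1)}{1-r}\,dt\longrightarrow0\qquad(r\uparrow1).
$$
By Fatou's lemma along a sequence $r_j\uparrow1$, the difference quotient has lower limit $0$ for a.e. $(w,t)$.

*Conclusion.* For $\Omega_w\ne\emptyset$, let $t_w=\inf_{\Omega_w}u(\cdot,w)$. If $t>t_w$, then $m_{w,t}(1)>0$. So Lemma 3(b) shows that, for a.e. $w$,
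$$
|\{u^\#(\cdot,w)<t\}|\le|\{u(\cdot,w)<t\}|\qquad\text{for a.e. }t\in(t_w,0).
$$

Put $v=\max(u^\#(\cdot,w),t_w)$. The same inequality holds for $v$ for a.e. $t<0$, since $\{v<t\}$ is empty when $t\le t_w$. Also $v\le\bar u(\cdot,w)$, by Lemma 2(2) and because $\bar u(\cdot,w)\ge t_w$. By Lemma 4, $u(\cdot,w)$ is invariant for a.e. $w$. By continuity, $u$ is invariant.

For the statement about the ball, apply this with $k=1$ and $a_1=1$ in every unitary coordinate system. These circle actions generate $U(n)$, so $u$ is radial. ∎

## 5. Proof of Theorem B

Existence for $M<(n+1)^n$ is (T5). Every solution is invariant, by Theorem A with $f(t)=ce^{-t}$. It remains to prove uniqueness and nonexistence among invariant functions.

### Geodesics

Let $u_0,u_1\in\mathcal P(\Omega)$ be invariant. Apply Lemma 1 on the annulus, with data $u_0$ on $|\zeta|=1$ and $u_1$ on $|\zeta|=e$. The envelope is invariant in $z$ and radial in $\zeta$. Put $u_\tau=W_{e^\tau}$ for $0\le\tau\le1$. Then $u_\tau$ is convex in $\tau$, and
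$$
I(u_\tau)\le(1-\tau)I(u_0)+\tau I(u_1). \tag{5.1}
$$
With $C=\|u_1-u_0\|_\infty$, the functions $u_0-C\tau$ and $u_1-C(1-\tau)$ are competitors. Together with convexity, this gives
$$
\|u_\tau-u_0\|_\infty\le C\tau,\qquad\|u_\tau-u_1\|_\infty\le C(1-\tau). \tag{5.2}
$$

Define
$$
\sigma_\tau(t)=|\{u_\tau<t\}|,\qquad p_\tau(t)=e^{-t}\sigma_\tau(t),\qquad Z(\tau)=\int_\Omega e^{-u_\tau}dV=\int_{\mathbb R}p_\tau(t)\,dt .
$$
The domain
$$
\{(z,\eta_1,\eta_2):z\in\Omega,\ 0<\operatorname{Re}\eta_1<1,\ u_{\operatorname{Re}\eta_1}(z)<\operatorname{Re}\eta_2\}
$$
is pseudoconvex, and its nonempty fibres are balanced. Since $k=n$, (T3) and (2.2) show that $\log\sigma_\tau(t)$ is concave on the convex set $\{0<\tau<1,\ t>u_\tau(0)\}$. For $t\le u_\tau(0)$ we have $\sigma_\tau(t)=0$. So $p_\tau(t)$ is log-concave on $(0,1)\times\mathbb R$. By (T4) and (5.2), $\log Z$ is concave and continuous on $[0,1]$.

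We can pass to the endpoints using (5.2) and the fact that each $\sigma_\tau$ is nondecreasing and left-continuous. This gives
$$
p_\tau\big((1-\tau)t_0+\tau t_1\big)\ge p_0(t_0)^{1-\tau}p_1(t_1)^\tau,\qquad0<\tau<1. \tag{5.3}
$$

Suppose now that $u_0$ solves (KE$_M$). By (5.2),
$$
\log Z(\tau)-\log Z(0)=\frac1M\int_\Omega(u_0-u_\tau)(dd^cu_0)^n+O(\tau^2).
$$
Then (2.1) and (5.1) give
$$
(\log Z)'(0+)\le\kappa:=\frac{I(u_1)-I(u_0)}{(n+1)M}. \tag{5.4}
$$

### Uniqueness

Let $u_0$ and $u_1$ both be solutions. Reversing $\tau$ in (5.4) gives $(\log Z)'(1-)\ge\kappa$. So the concave function $\log Z$ is affine.

By (5.3) and the equality case in (T4), for $i=0,1$ there are $c_i>0$ and $b_i\in\mathbb R$ with
$$
\sigma_i(t)=c_i\,\sigma_{1/2}(t-b_i)\qquad\text{for a.e. }t .
$$
Each $u_\tau$ is continuous and vanishes on $\partial\Omega$. Hence $\sigma_\tau(t)=|\Omega|$ for $t>0$, and $\sigma_\tau(t)<|\Omega|$ for $t<0$. This forces $c_i=1$ and $b_i=0$.

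So $u_0$, $u_{1/2}$ and $u_1$ have the same distribution. We have $u_{1/2}\le\frac12(u_0+u_1)$, and the two sides have the same integral, so they are equal. The three functions also have the same $L^2$ norm. The parallelogram law gives $u_0=u_1$.

### Nonexistence

Let $u_0$ be a solution. Let $g$ be the pluricomplex Green function of $\Omega$ with pole at $0$ [De]. It is invariant, continuous off $0$ and zero on $\partial\Omega$. Moreover $g-\log|z|^2$ is bounded and $(dd^cg)^n=\delta_0$. For $T>0$, take
$$
u_1=\max\{(n+1)g,\,-T-1\}\in\mathcal P(\Omega).
$$
Then $I(u_1)=(n+1)^n(T+1)$ and $p_1(-T)\ge ce^{T/(n+1)}$, with $c>0$ independent of $T$.

The function $p_0$ is bounded. Put $c'=c/\sup p_0$. By (5.3),
$$
p_\tau\big((1-\tau)t-\tau T\big)\ge p_0(t)\,\big(c'e^{T/(n+1)}\big)^\tau .
$$
Integrating over $t<0$ gives
$$
\int_{-\infty}^{-\tau T}p_\tau\ge(1-\tau)\big(Z(0)-|\Omega|\big)\big(c'e^{T/(n+1)}\big)^\tau .
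$$
Since $u_0<0$ in $\Omega$, (5.2) shows that $\sigma_\tau(-\tau T)\to|\Omega|$ as $\tau\downarrow0$. Hence
$$
\int_{-\tau T}^\infty p_\tau\ge|\Omega|+\tau T|\Omega|+o(\tau).
$$

Add the last two inequalities and let $\tau\downarrow0$:
$$
Z'(0+)\ge T|\Omega|+\big(Z(0)-|\Omega|\big)\Big(\frac T{n+1}+\log c'-1\Big).
$$
Compare this with (5.4), divide by $T$, and let $T\to\infty$. We obtain
$$
\frac{(n+1)^n}M\ge1+\frac{n|\Omega|}{Z(0)}>1 .
$$
So $M<(n+1)^n$. ∎

## 6. Proof of Theorem C

For $L\ge1$ and $z\in(\mathbb C^*)^n$, put
$$
y(z)=\big(L^{-1}\log|z_1|,\ L\log|z_1z_2|,\ \log|z_3|,\dots,\log|z_n|\big),\qquad\Omega_L=\{|y(z)|<1\}.
$$
The function $|y|^2$ is a positive definite quadratic form in the $\log|z_j|$, so it is strictly psh. Thus $\Omega_L$ is a smooth bounded strongly pseudoconvex domain, invariant under the torus $(S^1)^n$. We show that, for large $L$, the maximizer in (T5) is not torus-invariant. The constants $c,C>0$ below depend only on $n$ and $M$.

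*Torus-invariant functions.* A torus-invariant $u\in\mathcal P(\Omega_L)$ has the form $\phi(y)$, where $\phi$ is convex on the unit ball of $\mathbb R^n$ and zero on its boundary. The linear map $(\log|z_j|)_j\mapsto y$ has determinant $1$. So the push-forward of $(dd^cu)^n$ under $y$ is a dimensional constant times the real Monge–Ampère measure of $\phi$.

Let $d=-\min\phi$. For $|p|<d/4$, the function $\phi(y)-p\cdot y$ attains its minimum at a point where $\phi<-d/2$. So the subgradient image of $\{\phi<-d/2\}$ contains a ball of radius $d/4$. Hence $I(u)\ge cd^{n+1}$, and
$$
\mathcal F_M(u)\le d-cd^{n+1}\le C. \tag{6.1}
$$

*A better competitor.* Use the coordinates $(z_1,w,z_3,\dots,z_n)$ with $w=z_1z_2$. In these coordinates $dV$ is $|z_1|^{-2}$ times Lebesgue measure. Put
$$
P_\delta=\big\{\,|\log|z_1||<\delta L,\quad|w-1|<\delta/L,\quad|z_j-1|<\delta\ \ (j\ge3)\,\big\}.
$$
Fix $\delta=\delta(n)$ so small that $P_{2\delta}\subset\Omega_L$ for all $L\ge1$, and let $K=\overline{P_\delta}$. Then
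$$
|K|\ge cL\cdot L^{-2},\qquad|\Omega_L|\le CL\cdot L^{-1}.
$$

Up to a dimensional constant, the capacity of a product of planar condensers is the product of their capacities [Bł1]. For $(K,P_{2\delta})$, the first factor is a constant times $1/L$, and the other factors do not depend on $L$. Hence
$$
\operatorname{Cap}(K,\Omega_L)\le\operatorname{Cap}(K,P_{2\delta})\le C/L .
$$

The set $K$ is regular, so its relative extremal function $h$ lies in $\mathcal P(\Omega_L)$. It equals $-1$ on $K$, and $I(h)=\operatorname{Cap}(K,\Omega_L)$. With $T=L^{1/(n+1)}$,
$$
\mathcal F_M(Th)\ge T+\log\frac{|K|}{|\Omega_L|}-\frac{CT^{n+1}}L\ge L^{1/(n+1)}-\log L-C .
$$
For large $L$ this exceeds the bound in (6.1).

So the smooth solution given by (T5) is not torus-invariant. Its orbit under the torus is a continuum of solutions. ∎

These solutions define distinct Kähler forms, since a potential vanishing on the boundary is determined by its form. The example also shows that the fixed-point hypothesis in Theorem A cannot be dropped.

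## 7. Proof of Theorem D

Take $\rho=|z|^2-1$, and let $u\ge A\rho$. Put
$$
\omega(\delta)=2A\delta+\sup_{|z-z'|\le\delta}|u(z)-u(z')| .
$$
Let $\mathcal C$ be the set of $v\in\mathcal P(B)$ that satisfy (1.1), $v\ge A\rho$ and $|v(z)-v(z')|\le\omega(|z-z'|)$. It contains $u$.

The set $\mathcal C$ is compact in $C(\bar B)$ by the Arzelà–Ascoli theorem, because both conditions in (1.1) are closed. For the first, $I$ is the supremum of the continuous functionals $\int(-v-\varepsilon)_+(dd^cv)^n$. For the second, argue as in the proof of (3.3).

Fix a circle action that rotates one coordinate in some unitary coordinate system. We claim that $v^\#\in\mathcal C$ whenever $v\in\mathcal C$. By Lemma 1 and (3.3), only the modulus of continuity needs checking.

Let $W$ be the envelope associated with $v$, and let $h\in\mathbb C^n$. On $B\times\mathbb D$ define
$$
V(z,\zeta)=\max\{W(z,\zeta),\ W(z+h,\zeta)-\omega(|h|)\}\quad\text{if }z+h\in B,
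$$
and $V=W$ otherwise. Where $z+h\in\partial B$, we have $W(z,\zeta)\ge-2A|h|\ge-\omega(|h|)$. So $V$ is psh. It is a competitor because rotations are isometries. Thus $V\le W$, which proves the claim.

Now choose $v\in\mathcal C$ that maximizes $\int_B|v|$. Then $\int|v^\#|\le\int|v|$. By (3.3), the distribution functions of $v^\#$ and $v$ therefore agree a.e. Since $v^\#\le\bar v$, Lemma 4 shows that $v$ is invariant. This holds for every such circle action, so $v$ is radial. This proves (1.1).

For (1.2), outer regularity of capacity lets us assume that $K$ is a finite union of closed balls. Its relative extremal function $u$ then lies in $\mathcal P(B)$, equals $-1$ on $K$, and has $I(u)=\operatorname{Cap}(K,B)$.

Let $v=\phi(\log|z|^2)$ be given by (1.1). The Monge–Ampère mass of $v$ on $\{\log|z|^2<s\}$ is $\phi'(s)^n$ for a.e. $s$. So $I(v)=\int_{-\infty}^0(\phi')^{n+1}ds$.

Define $R>0$ by $|K|=e^{-nR}|B|$. By (1.1) we have $|\{v\le-1\}|\ge|K|$, so $\phi(-R)\le-1$. Hölder's inequality gives
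$$
1\le\int_{-R}^0\phi'\,ds\le R^{n/(n+1)}\operatorname{Cap}(K,B)^{1/(n+1)},
$$
which is (1.2).

For $K=\{|z|^2\le e^{-R}\}$, the extremal function is $\max(R^{-1}\log|z|^2,-1)$ and the capacity is $R^{-n}$. So equality holds. ∎

As a consequence, we get the Brezis–Merle–Demailly inequality with its exact constant.

**Corollary.** *Let $u$ belong to Cegrell's class $\mathcal F(B)$, with total Monge–Ampère mass $M>0$. Then $|\{u<-s\}|\le|B|\,e^{-ns/M^{1/n}}$ for all $s>0$. If $M<n^n$, then*
$$
\frac1{|B|}\int_Be^{-u}dV\le\Big(1-\frac{M^{1/n}}n\Big)^{-1}.
$$
*Both inequalities are equalities for $u=M^{1/n}\log|z|^2$.*

*Proof.* Apply (1.2) to compact subsets of $\{u<-s\}$, and use the standard bound $\operatorname{Cap}(\{u<-s\},B)\le Ms^{-n}$ (see [ACKPZ]). Then use $\int_Be^{-u}dV=|B|+\int_0^\infty e^s|\{u<-s\}|\,ds$. ∎
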